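# Bounded irregularity and the six operations for holonomic $\mathcal D$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using restriction to curves, we attach an integer, the *irregular degree*, to every holonomic complex on a smooth complex algebraic variety. It is insensitive to the rank: the complexes of degree $\le d$ form a thick subcategory. We prove that it grows at most polynomially under the six operations, nearby cycles and passage to subquotients. For connections of bounded rank, it is bounded exactly when the slopes at infinity are. This answers a question of Teyssier for algebraic varieties. As an application, the Gauss–Manin systems of all the objects in the Tannakian category of an irregular connection have only finitely many slopes in total.

---

Let $U$ be the complement of a divisor $D$ in a smooth proper variety. Following Deligne [EK], one bounds the ramification of an $\ell$-adic local system on $U$, or the irregularity of a connection, by bounding it on every curve in terms of the contact of the curve with $D$. But direct images leave the class of local systems, and duality is not compatible with restriction to curves. This led Teyssier [Tey] to the following

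**Question 1.** *Is there a way to bound the irregularity of holonomic $\mathcal D$-modules which is respected by the usual functors?*

The known bounds are of two kinds. Those of the first kind also bound the rank. This is the case for Bernstein's multiplicity [Bern], for Sawin's complexity of $\ell$-adic sheaves [SFFK], and for the families studied in [HT1] and [Moc2]. They are not preserved by direct sums.

Those of the second kind ignore the rank, as slopes do, and so define categories. Teyssier's nearby slopes are compatible with duality and proper direct image [Tey]. In positive characteristic, the bounds of Hu and Teyssier [HT2] are compatible with finite direct image, and Orgogozo [Org] proves stability theorems for sheaves made tame by a fixed cover. To our knowledge, no bound of this kind for irregular $\mathcal D$-modules was known to be compatible with all six operations. The obvious candidates fail: we show in 6.3 that bounded slopes on curves are not preserved by direct image, nor bounded nearby slopes by tensor product.

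Our idea is to bound the exponential factors themselves rather than their pole orders, *with no limit on the number of equations used*. Let $K$ be the algebraic closure of $\mathbb C(t)$ in the field of Puiseux series, and let $O$ be its valuation ring. Let $X\subset \mathbb A^n$ be a smooth closed subvariety and let $\mathcal M\in D^b_{\rm hol}(X)$. An *arc* is a point $x\in X(K)$. The Levelt–Turrittin theorem attaches to the restriction of $\mathcal M$ to $x$ a finite set $\operatorname{Exp}_x\mathcal M\subset K/O$ of exponential factors.

A *bound* for $\mathcal M$ is a pair of finite sets $\mathcal S\subset \mathbb C[x_1,\dots,x_n]$ and $\mathcal P\subset\mathbb C[x_1,\dots,x_n,u]$ with the following properties.

* **(S)** If $\gamma:C\to X$ is a morphism from a smooth connected curve on which each element of $\mathcal S$ is zero or invertible, then $\gamma^+\mathcal M$ has $\mathcal O_C$-coherent cohomology.
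* **(E)** For every arc $x$, every element of $\operatorname{Exp}_x\mathcal M$ is the class of a root of a nonzero polynomial $P(x,\cdot)$ with $P\in\mathcal P$.

The *irregular degree* $\delta(\mathcal M)$ is the least $d\ge 2$ such that $\mathcal M$ has a bound made of polynomials of degree $\le d$. For an arbitrary smooth variety, we fix a finite cover by embedded affine open sets and take the maximum. Another choice changes $\delta$ at most polynomially (4.3). Our main result is the

**Theorem 1.** *(i) The irregular degree of a holonomic complex is finite. The complexes of irregular degree $\le d$ form a triangulated subcategory stable under direct summands.*

*(ii) Let $f:X\to Y$ be a morphism of smooth varieties and let $g\in\mathcal O(X)$. There is a constant $\kappa$ with the following property. If $\mathcal M,\mathcal M'\in D^b_{\rm hol}(X)$ and $\mathcal N\in D^b_{\rm hol}(Y)$ have irregular degree $\le d$, then*
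$$f_+\mathcal M,\qquad f^+\mathcal N,\qquad \mathcal M\otimes\mathcal M',\qquad \mathbb D\mathcal M,\qquad \psi_g\mathcal M$$
*and all subquotients of the modules $\mathcal H^k\mathcal M$ have irregular degree $\le d^\kappa$.*

The remaining operations are composites of these. The heart of the matter is the direct image, for which we have an explicit result. For a polynomial $F$ and a variable $x$, we define in 1.4 a finite set $\Delta_x(F)$ of generalized discriminants.

**Theorem 2.** *Let $p:\mathbb A^n\times\mathbb A^1\to\mathbb A^n$ be the projection $(y,x)\mapsto y$, and let $(\mathcal S,\mathcal P)$ be a bound for $\mathcal M\in D^b_{\rm hol}(\mathbb A^{n+1})$. Put $\mathcal T=\{1\}\cup\mathcal S\cup\bigcup_{P\in\mathcal P}\Delta_u(P)$. Then*
$$\mathcal S'=\bigcup_{S,T\in\mathcal T}\Delta_x(ST),\qquad \mathcal P'=\bigcup_{P\in\mathcal P,\ T\in\mathcal T}\Delta_x(PT)$$
*is a bound for $p_+\mathcal M$. In particular $\delta(p_+\mathcal M)\le 32\,\delta(\mathcal M)^4$.*

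This is a stationary phase principle: the exponential factors of a direct image are critical or boundary values of exponential factors. Precise formulas of this type are known for the Fourier transform in one variable [Mal], [Sab1], and for exponential twists of regular modules [Rou]. Here $\mathcal M$ is arbitrary and may have turning points. For $\mathcal P=\{u\}$, one recovers the regularity of the Gauss–Manin connection.

The irregular degree is related to the classical notions by the

**Theorem 3.** *Let $U$ be the complement of a strict normal crossing divisor $D$ in a smooth projective variety.*

*(i) Let $E$ be a connection on $U$. Let $\langle E\rangle$ be the smallest class containing $E$ and all regular connections, and stable under tensor products, duals, subquotients and extensions. Then $\delta$ is bounded on $\langle E\rangle$.*

*(ii) On a set of connections of bounded rank, $\delta$ is bounded if and only if the generic slopes along $D$ are bounded.*

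Let us describe the proofs. The difficulty in theorem 2 is that exponential factors are defined only modulo $O$. So the polynomial accounting for a given factor changes from one region of a fibre to another, in a way that depends on $\mathcal M$. We view the fibre as a non-archimedean line. Near a non-critical value $c$, all the relevant roots are affine functions of $x$ modulo $O$. A connectedness argument shows that near $c$, the module has the same exponential factors as a direct sum of rank one connections. An index formula carries this to the direct images, and rules out $c$.

For duality and subquotients, we use that a generic Gaussian Fourier transform turns a holonomic module into a connection on the whole affine space. For connections, duality does commute with restriction to curves.

The theorem of Kedlaya [Ked1], [Ked2] and Mochizuki [Moc1] is used throughout. Theorem 3 (ii), and nothing else, relies on the preprint [Moc2]. Proposition 2.3.1 is in the spirit of Deligne's letter to Katz on the semicontinuity of irregularity [DMR], and the elimination of one variable at a time is borrowed from Collins [Col].

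We now turn to irregular periods. In [Tey], the slopes of a Gauss–Manin system are bounded under a goodness and a non-characteristic hypothesis. Neither is needed in the

**Theorem 4.** *Let $f$ be a function on a smooth variety $X$. There is a constant $\kappa$ such that for every $\mathcal M\in D^b_{\rm hol}(X)$, the slopes of the modules $\mathcal H^kf_+\mathcal M$ at all points of $\mathbb P^1$, and the nearby slopes of $\mathcal M$ associated to $f$, have numerator and denominator $\le\delta(\mathcal M)^\kappa$. In particular, only finitely many slopes occur when $\mathcal M$ runs through a class $\langle E\rangle$ as in theorem 3.*

The method also gives an analogue of the Deligne–Illusie theorem [Ill]. Here exponential factors are counted with the alternating sum of their multiplicities in the cohomology modules.

**Theorem 5.** *Let $f:X\to Y$ be a morphism of smooth varieties. If $\mathcal M$ and $\mathcal M'$ have the same exponential factors on every arc, then so do $f_+\mathcal M$ and $f_+\mathcal M'$.*

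Two limitations should be pointed out. Question 1 was asked for complex manifolds, and we treat only algebraic varieties. Also, our bound for nearby slopes is uniform in $\mathcal M$ but depends on $f$, whereas that of [Tey] is uniform in $f$ for a fixed $\mathcal M$.

## 1. Notations

**1.1.** Unless otherwise stated, varieties are smooth and separated over $\mathbb C$, and curves are smooth and connected. We write $f^+$ and $\otimes$ for the derived inverse image and tensor product of $\mathcal O$-modules, $f_+$ for the direct image, $\mathbb D$ for duality and $\psi$ for nearby cycles. We freely use base change, the projection formula and the localization triangle [HTT, 1.7].

A *connection* is an $\mathcal O$-coherent $\mathcal D$-module, and $\mathcal E^g=(\mathcal O,d+dg)$. A complex is *smooth* if its cohomology modules are connections. For smooth complexes, inverse images commute with cohomology.

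**1.2.** Let $v$ be the valuation of $K$ and put $|a|=e^{-v(a)}$. We write $a\equiv b$ if $|a-b|\le1$, and $\log^+=\max(\log,0)$.

A *pointed curve* is a curve $C$ with an embedding $\eta:\mathbb C(C)\to K$. The valuation singles out a point $0$ of the completion of $C$. For $\mathcal N\in D^b_{\rm hol}(C)$, each $\mathcal H^k\mathcal N$ becomes, over the field of Puiseux series, a sum of modules $\mathcal E^\varphi\otimes R$ with $\varphi\in K/O$ and $R$ regular. We denote by $\operatorname{Exp}\mathcal N$ the set of those $\varphi$ occurring for some $k$, and by $m_\varphi(\mathcal N)$ the alternating sum of the ranks with which $\varphi$ occurs. We put
$$\operatorname{irr}\mathcal N=\sum_\varphi m_\varphi(\mathcal N)\log^+|\varphi| .$$
Up to a positive factor depending only on $\eta$, this is the alternating sum of the irregularity numbers at $0$.

These invariants do not change if we *refine* $C$, that is, replace it by a pointed curve dominating it. After refining, any finite set of elements of $K$ consists of functions on $C$.

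An arc $x\in X(K)$ can be written $\gamma\circ\eta$ with $\gamma:C\to X$. We define
$$\operatorname{Exp}_x\mathcal M=\operatorname{Exp}\gamma^+\mathcal M,\qquad h_{\mathcal M}(x)=\operatorname{irr}\gamma^+\mathcal M .$$
If $x$ extends to an $O$-point of a variety and $F$ is a divisor on that variety, then $v(x^*F)$ denotes the valuation at $x$ of a local equation of $F$.

**1.3.** A morphism from a curve to $\mathbb A^n$ is *adapted* to a set of polynomials if each of them becomes zero or invertible on the curve. For $F=\sum f_ix^i$, the polynomials $F_k=\sum_{i\le k}f_ix^i$ with $k\geq 1$ are the *truncations* of $F$ in $x$.

**Lemma 1.3.1.** *Let $\iota:X\to\mathbb A^n$ be a closed subvariety.*

*(a) A bound for $\mathcal M$ is a bound for its shifts and direct summands. The union of bounds for two terms of a distinguished triangle is a bound for the third.*

*(b) If $f:Y\to X$ is given by polynomials of degree $\le e$, with $e\geq 1$, then $\delta(f^+\mathcal M)\le e\,\delta(\mathcal M)$.*

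*(c) Adding equations of $X$ to $\mathcal S$ turns a bound for $\mathcal M$ into a bound for $\iota_+\mathcal M$.*

*(d) If $\delta(\mathcal M),\delta(\mathcal M')\le d$, then $\delta(\mathcal M\otimes\mathcal M')\le 2d^2$.*

*Proof.* (a) and (b) are immediate. In (c), an adapted curve or an arc either lies in $X$ or misses it, and we apply base change. For (d), exponential factors add under tensor product. So we may take $\mathcal S\cup\mathcal S'$ and the resultants $\operatorname{Res}_w(P_k(x,w),P'_l(x,u-w))$ of the truncations in $u$ of all $P\in\mathcal P$ and $P'\in\mathcal P'$. ∎

**1.4.** Let $F=\sum f_i(w)x^i\in\mathbb C[w_1,\dots,w_m,x]$ have degree $\le d$. We define $\Delta_x(F)\subset\mathbb C[w]$ as the set of the $f_i$ together with all minors of the Sylvester matrices of $(F_k,\partial_xF_k)$, for $1\le k\le \deg_xF$. Its elements have degree $\le 2d^2$.

**Lemma 1.4.1.** *Let $C$ be a curve over $\mathbb C$ or $K$, and let $C\to\mathbb A^m$ be adapted to $\Delta_x(F)$. Then either $F$ vanishes on $C\times\mathbb A^1$, or its leading coefficient on $C$ is invertible and its reduced zero locus is finite étale over $C$.*

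*Proof.* Let $f_k$ be the last coefficient which is nonzero on $C$. It is invertible, and we may suppose $k\ge1$. The Sylvester matrix of $(F_k,\partial_xF_k)$ has constant rank, so the number of distinct roots of $F$ is constant on $C$. Since $C$ is normal, the monic squarefree part of $F$ has regular coefficients. It has the same roots as $F$ at every point, so these roots are everywhere simple. ∎

## 2. Preliminaries on irregularity in the case of good formal structure

**2.1.** Let $D$ be a strict normal crossing divisor in a quasi-projective variety $Y$. Let $E$ be a connection of rank $r$ on $Y\setminus D$ and let $\mathcal E$ be its direct image on $Y$.

We say that $E$ has *good formal structure* if the following holds at each point of $D$, in coordinates such that $D=\{x_1\cdots x_m=0\}$. After extracting roots of $x_1,\dots,x_m$, the completion of $\mathcal E$ is a sum of modules $\mathcal E^\varphi\otimes R_\varphi$ with $R_\varphi$ regular, and the $\varphi$ and their differences are zero or units divided by monomials in $x_1,\dots,x_m$.

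For a component $F$ of $D$, we denote by $r_F$ the generic irregularity of $E$ along $F$. We use the following known results.

* **(G1)** Good formal structure is achieved after a projective birational morphism which is an isomorphism above $Y\setminus D$ [Ked1], [Ked2], [Moc1].
* **(G2)** In the good case, after extracting roots as above, $\mathcal E$ has a locally free algebraic lattice whose completion is a direct sum of lattices on which $\nabla-d\varphi$ is logarithmic [Ked1, §4.5], [Ked2, 5.3.4].
* **(G3)** In the good case, if $Y$ is a surface, the Euler characteristic of the stalk of $\operatorname{Sol}\mathcal E^{\rm an}$ is $0$ at the crossing points of $D$. It is $-r_F$ on the complement $F^\circ$ of these points in $F$. See [HT1, §5], based on [Sab2], or [KT, §3].

The next statement is a convenient algebraic form of (G2).

**Proposition 2.1.1.** *Suppose that $E$ has good formal structure. There are finitely many flat quasi-finite morphisms $Y_i\to Y$ covering $Y$, in which the preimage $D_i$ of $D$ has normal crossings, and bases of $E$ on $Y_i\setminus D_i$ in which the connection matrix is*
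$$\operatorname{diag}(d\varphi_{i1},\dots,d\varphi_{ir})+\Theta_i .$$
*Here $\Theta_i$ is logarithmic, and each $\varphi_{ij}$ is zero or the inverse of a function on $Y_i$ vanishing only on $D_i$.*

*Every arc $x$ of $Y\setminus D$ extending to $Y(O)$ lifts to some $Y_i(O)$. The exponential factors of $E$ at $x$ are then the $\varphi_{ij}(x)$, and*
$$h_E(x)=\sum_F r_F\,v(x^*F).\tag{2.1.2}$$

*Proof.* We work at a point, after extracting roots. Let $B$ be the henselian local ring and let $\omega$ be the connection matrix in a basis of the lattice of (G2). Modulo logarithmic matrices, $\omega$ equals $\sum d\varphi\cdot\hat e_\varphi$, where the $\hat e_\varphi\in M_r(\hat B)$ are the projectors.

Let $\mathcal A$ be the finite $B$-algebra of those $a\in M_r(B)$ such that $[\omega,a]$ is logarithmic. By flatness, its completion $\hat{\mathcal A}$ is the analogous algebra over $\hat B$, so it contains the $\hat e_\varphi$. Since $B$ is henselian, there is a complete system of orthogonal idempotents $e_\varphi\in\mathcal A$ congruent to the $\hat e_\varphi$ modulo the maximal ideal of $B$. The unit $\sum e_\varphi\hat e_\varphi$ of $\hat{\mathcal A}$ conjugates $\hat e_\varphi$ to $e_\varphi$. Hence $\omega$ also equals $\sum d\varphi\cdot e_\varphi$ modulo logarithmic matrices. We pass to a basis over $B$ adapted to the $e_\varphi$.

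It follows that $x_k\partial_k\varphi\in B[1/x_1\cdots x_m]+\hat B$ for $k\le m$. Let $\pi_k$ be the projection onto the monomials with negative exponent in $x_k$. It preserves $B[1/x_1\cdots x_m]$, because the Taylor coefficients in $x_k$ of an algebraic series are algebraic. Dividing the finitely many coefficients of $\pi_k(x_k\partial_k\varphi)$ by their exponents, we see that $\pi_k\varphi$ is algebraic. So
$$\varphi-(1-\pi_1)\cdots(1-\pi_m)\varphi$$
is an algebraic representative of $\varphi$ modulo $\hat B$. Everything is now defined on an étale neighbourhood, and the first assertion follows by quasi-compactness.

Arcs lift because $O$ is henselian with algebraically closed fraction field. On the lifted arc, the matrix of $t\partial_t$ is $\operatorname{diag}(t\varphi_j')$ plus a matrix with entries in $O$. Let us check that such a system has exponential factors $\varphi_j$. After a ramification and a twist, its entries lie in $\mathbb C((t))$ and $\varphi_1=0$. If no $\varphi_j$ has a pole, the system is regular. Otherwise, let $k\geq 1$ be the highest pole order. The leading matrix is diagonal and not scalar. The classical splitting lemma gives a gauge transformation, congruent to $1$ modulo $t^k$, which splits the system along its eigenspaces. This changes the matrix only by entries without poles, and we conclude by induction on $r$.

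Thus $h_E(x)$ is the valuation at $x$ of the sum over $j$ of the polar divisors of the $\varphi_{ij}$. Testing on general curves transverse to $D$ shows that this sum is the pull-back of $\sum r_FF$. This gives (2.1.2). ∎

### 2.2. Families of punctured lines

Let $C$ be a curve and let $A$ be a finite set of functions on $C$ with disjoint graphs. Let $V\subset C\times\mathbb A^1$ be the complement of these graphs and let $p:V\to C$ be the projection. If $C$ is pointed, the arcs of $V$ above $\eta$ form the set $K\setminus A$.

**Proposition 2.2.1.** *Suppose that $C$ is pointed. Let $G_1,\dots,G_s$ be connections on $V$, and put $h=\sum n_ih_{G_i}$ with $n_i\in\mathbb R$.*

*(i) Let $W$ be $K\setminus A$, or a closed annulus in $K\setminus A$ with radii in $|K^\times|$. If $h$ takes integer values on $W$, then it is constant on $W$.*

*(ii) If $h=0$ on $K\setminus A$, then $\sum n_i\operatorname{irr}(p_+G_i)=0$.*

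*Proof.* We may suppose that $0\notin C$. Let $\overline C$ be the completion of $C$. By (G1), there is a projective compactification $Y$ of $V$, dominating $\overline C\times\mathbb P^1$, on which all the $G_i$ have good formal structure.

By (2.1.2), $h$ is the Weil function of a real divisor supported on $Y\setminus V$. So it extends to a continuous function on the complement of $A$ in the Berkovich affine line over the completion $\hat K$ of $K$. This space and its closed annuli are connected, and their $K$-points are dense. This proves (i).

Let $q:Y\to\overline C$ be the projection. The functor $\operatorname{Sol}$ commutes with direct image by $q$, up to a shift. For a meromorphic connection on a curve, the Euler characteristic of the stalk of $\operatorname{Sol}$ at a pole is minus the irregularity. So (G3) gives
$$\operatorname{irr}(p_+G_i)=\lambda\sum_{F\subset q^{-1}(0)}\chi(F^\circ)\,r_F(G_i),$$
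with $\lambda$ independent of $i$. A curve transverse to such an $F$ at a point of $F^\circ$ gives an arc $x_F\in K\setminus A$, and $h_{G_i}(x_F)=r_F(G_i)\,v(x_F^*F)$. If $h=0$, we get $\sum n_ir_F(G_i)=0$ for each $F$. This proves (ii). ∎

### 2.3. A smoothness criterion

We keep the notations of 2.2 and put $D=(C\times\mathbb P^1)\setminus V$.

**Proposition 2.3.1.** *Let $G$ be a connection on $V$. Suppose that $h_G(\zeta)/v(\zeta^*D)$ takes finitely many values when $\zeta$ runs through the arcs of $V$ which extend to $O$-points of $C\times\mathbb P^1$ centred on $D$. Then $p_+G$ is smooth.*

*Proof.* Let $\pi:Y\to C\times\mathbb P^1$ be a sequence of blow-ups above $D$ after which $G$ has good formal structure. Write $\pi^*D=\sum m_FF$. If $F$ meets $F'$, then by (2.1.2) the arcs through the crossing point give all the ratios
$$\frac{ar_F+br_{F'}}{am_F+bm_{F'}},\qquad a,b\ge1 .$$
Hence $r_F/m_F=r_{F'}/m_{F'}$. By connectedness, $r_F/m_F$ has a constant value $\sigma$ on the preimage of a given component $D_0$ of $D$.

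Let $\mathcal G$ be the direct image of $G$ on $C\times\mathbb P^1$. For $z\in D_0$, (G3) gives
$$\chi(\operatorname{Sol}\mathcal G^{\rm an})_z=-\sigma\sum_Fm_F\,\chi(F^\circ\cap\pi^{-1}(z))=-\sigma .$$
Indeed, the sum equals $1$ when $\pi$ is the identity, and blowing up a point does not change it. So the local Euler characteristic is constant on $V$ and on each component of $D$.

By Kashiwara's index theorem [HTT, 4.6], the characteristic cycle of the module $\mathcal G$ is a combination of the zero section and the conormals to the components of $D$. Since $D$ is étale over $C$, Kashiwara's estimate for proper direct images [Kas, 4.27] shows that $p_+G$ is smooth. ∎

**2.4.** We will also need the following

**Lemma 2.4.1.** *A holonomic complex $\mathcal M$ on a surface is smooth if its inverse image to every curve is smooth.*

*Proof.* For an embedded curve $i$ and a module $\mathcal N$, the complex $i^+\mathcal N$ lies in degrees $-1$ and $0$. So the cohomology modules of $i^+\mathcal H^k\mathcal M$ are subquotients of those of $i^+\mathcal M$. We may therefore suppose that $\mathcal M$ is a module.

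Suppose that the locus where $\mathcal M$ is not a connection has a component of dimension $1$. A transverse curve at a general point of it is non-characteristic. By [Kas, 4.7], the restriction of $\mathcal M$ to this curve is not a connection, which is excluded.

So this locus is finite. The connection defined by $\mathcal M$ on its complement extends to a connection $\overline{\mathcal M}$ on the surface. The map $\mathcal M\to\overline{\mathcal M}$ is onto, and its kernel is a sum of Dirac modules. If the kernel were nonzero, $\mathcal H^{-1}i^+\mathcal M$ would contain a Dirac module for some $i$. ∎

## 3. Proof of theorem 2

### 3.1. Dévissage to the case of connections

Let $\gamma:C\to\mathbb A^n$ be adapted to $\mathcal S'$, and let $\mathcal M_C$ be the inverse image of $\mathcal M$ on $C\times\mathbb A^1$. Consider the elements of $\mathcal T$ which are not identically zero on $C\times\mathbb A^1$. By 1.4.1, their zero loci, and the unions of any two of them, are finite étale over $C$.

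We replace $C$ by a finite étale cover splitting all these loci. We get a finite set $A$ of functions with disjoint graphs such that
$$\text{every }T\in\mathcal T\text{ is zero, or a unit on }C\text{ times }\prod_{a\in A}(x-a)^{e_a}.\tag{3.1.1}$$
Moreover, each $a\in A$ is a root of some nonzero $T$.

Let $j:V\to C\times\mathbb A^1$ be the complement of the graphs, and let $i_a$ be the section defined by $a$. By (3.1.1), the sections $i_a$ and all curves mapping to $V$ are adapted to $\mathcal S$. So $i_a^+\mathcal M_C$ is smooth, and so is $j^+\mathcal M_C$ by 2.4.1. We have a distinguished triangle
$$\bigoplus_{a\in A}i_{a+}i_a^+\mathcal M_C[-1]\longrightarrow\mathcal M_C\longrightarrow j_+j^+\mathcal M_C\xrightarrow{+1}\tag{3.1.2}$$
By base change, $\gamma^+p_+\mathcal M$ thus lies in the triangulated category generated by the $i_a^+\mathcal M_C$ and the $p_+G$, where $G$ runs through the connections $\mathcal H^kj^+\mathcal M_C$. On every arc of $V$, the exponential factors of $G$ are among those of $\mathcal M$.

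### 3.2. Condition (S)

We have to show that $p_+G$ is smooth. Let $\zeta$ be an arc as in 2.3.1, centred on a component $D_0$ of $D$. The coefficients $p_k$ of $P=\sum p_ku^k\in\mathcal P$ belong to $\mathcal T$. By (3.1.1), either $p_k$ vanishes on $C\times\mathbb A^1$, or $v(p_k(\zeta))=e\,v(\zeta^*D)$ for an integer $e$ depending only on $p_k$ and $D_0$.

By the Newton polygon, the valuations of the nonzero roots of the nonzero polynomials $P(\zeta,\cdot)$ lie in $v(\zeta^*D)\,\Sigma$, for a finite set $\Sigma$ independent of $\zeta$. By condition (E) for $\mathcal M$, the ratio $h_G(\zeta)/v(\zeta^*D)$ takes finitely many values. We conclude with 2.3.1.

### 3.3. Condition (E)

Let $y\in\mathbb A^n(K)$. After refining, we may write $y=\gamma\circ\eta$ with $\gamma$ as in 3.1. Let $B\subset K$ be the finite set of roots of the nonzero polynomials $Q(y,\cdot)$ with $Q\in\mathcal P'$. We must prove that $\operatorname{Exp}_yp_+\mathcal M$ lies in the image of $B$ in $K/O$.

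Take $P\in\mathcal P$ with $P(y,\cdot,\cdot)\ne0$. Let $\Gamma_P\subset\mathbb A^2_K$ be the union of those components of its zero locus which are not lines $x=\text{constant}$. If $P(y,x,\cdot)\neq0$, then each of its roots $u$ gives a point $(x,u)$ of $\Gamma_P$.

Take $T\in\mathcal T$ with $T(y,\cdot)\ne0$. By 1.4.1 applied to $PT$, the reduced zero locus of $PT$ is finite étale over the $u$-line away from $B$. In particular, its components are disjoint there. Hence $\Gamma_P$ meets the lines $x=a$, for $a\in A$, only above $B$. This shows that $\operatorname{Exp}i_a^+\mathcal M_C$ lies in the image of $B$.

By 1.4.1 applied to $P$ and the variable $u$, the curve $\Gamma_P$ is étale over the $x$-line away from $A$. Let $\Gamma$ be the disjoint union of the parts of the $\Gamma_P$ lying above $\mathbb A^1_K\setminus B$. Theorem 2 is now a consequence of the

**Proposition 3.3.1.** *In the situation of 2.2, suppose that $C$ is pointed, and let $G$ be a connection on $V$. Let $B\subset K$ be finite. Let $u:\Gamma\to\mathbb A^1_K\setminus B$ be finite étale and let $x:\Gamma\to\mathbb A^1_K\setminus A$ be étale. Suppose that for every $x_0\in K\setminus A$, each element of $\operatorname{Exp}_{x_0}G$ is the class of an element of $B$ or of $u(x^{-1}(x_0))$. Then $\operatorname{Exp}p_+G$ lies in the image of $B$.*

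### 3.4. Proof of 3.3.1

Take $c\in K$ not congruent to any element of $B$. Choose $\rho\in|K^\times|$ with $\rho>1$ and $|b-c|>\rho^2$ for all $b\in B$. We refine $C$ whenever needed.

*Step 1: the exponential factors near $c$ are affine functions.* The residue characteristic is $0$, so a finite étale cover of a closed disc over $\hat K$ is trivial [Berk, 6.3.2]. Above the disc $|u-c|\le\rho^2$, the curve $\Gamma$ is therefore a finite union of sheets, on which
$$x=x_\alpha(u)=\sum_{k\geq 0} a_k(u-c)^k,\qquad a_0,a_1\in K .$$
Since $x$ is étale, $x_\alpha'$ does not vanish on this disc. Hence $|a_k|\rho^{2k-2}<|a_1|$ for $k\ge2$. Put
$$z_\alpha(x)=c+\frac{x-a_0}{a_1},\qquad \Omega_\alpha=\{x:\ |z_\alpha(x)-c|\le\rho\}.$$
For $|u-c|\le\rho$ and $k\geq 2$, we have $|a_k(u-c)^k/a_1|<\rho^{2-k}\le1$. So $z_\alpha(x_\alpha(u))\equiv u$ on this smaller disc, and $x_\alpha$ maps it onto $\Omega_\alpha$. We have found finitely many nonconstant affine functions $z_\alpha\in K[x]$ with the following property.

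* **(L)** The discs $\Omega_\alpha$ miss $A$. For $x\in K\setminus A$, every $\varphi\in\operatorname{Exp}_xG$ with $|\varphi-c|\le\rho$ is the class of some $z_\alpha(x)$.

Property (L) persists when $\rho>1$ is decreased.

Let $\Omega^*_\alpha$ be the annulus $1<|z_\alpha-c|\le\rho$. For $\beta\ne\alpha$, the locus $z_\alpha\equiv z_\beta$ is empty, the whole line, or a closed disc. So it is disjoint from the disc $|z_\alpha-c|\le1$, is contained in it, or strictly contains it. After decreasing $\rho$, we get for every pair $(\alpha,\beta)$ that $z_\alpha\equiv z_\beta$ holds either everywhere on $\Omega_\alpha$ or nowhere on $\Omega^*_\alpha$. In the first case, $z_\alpha$ can be discarded without affecting (L). Doing so repeatedly, we may suppose that
$$z_\alpha(x)\not\equiv z_\beta(x)\qquad\text{for }\beta\ne\alpha\text{ and }x\in\Omega_\alpha^*.\tag{3.4.1}$$

*Step 2: the multiplicities are constant on the annuli.* For $x\in\Omega^*_\alpha$, let $m_\alpha(x)$ be the multiplicity of $z_\alpha(x)$ as an exponential factor of $G$ at $x$. Let $W$ be a closed annulus $\rho'\le|z_\alpha-c|\le\rho$ with $\rho'\in|K^\times|$ and $\rho'>1$.

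For $\beta\neq\alpha$, the affine function $z_\alpha-z_\beta$ has no zero on $W$. So its absolute value attains its minimum on $W$, and this minimum is $>1$ by (3.4.1). Choose $s\in K$ with $1<|s|\le\rho$ and with $|s|$ smaller than all these minima. By (L), an exponential factor $\varphi$ of $G$ at $x\in W$ satisfies $\varphi\equiv z_\alpha(x)$ or $|\varphi-z_\alpha(x)|>|s|$. Hence on $W$ we have
$$h_{G\otimes\mathcal E^{-z_\alpha-s}}-h_{G\otimes\mathcal E^{-z_\alpha}}=m_\alpha\log|s| .$$
By 2.2.1 (i), $m_\alpha$ is constant on $W$, and therefore on $\Omega_\alpha^*$.

*Step 3: comparison with a split connection.* Define on $V$ the connection
$$G'=\bigoplus_\alpha(\mathcal E^{z_\alpha})^{m_\alpha}.$$
By (L), (3.4.1) and step 2, at every $x\in K\setminus A$ the connections $G$ and $G'$ have the same exponential factors in the range $1<|\varphi-c|\le\rho$, with the same multiplicities.

Take $s\in K$ with $1<|s|\le\rho$. For a connection $H$ on $V$, put
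$$g_H=h_{H\otimes\mathcal E^{-c-s}}-h_{H\otimes\mathcal E^{-c}} .$$
An exponential factor $\varphi$ contributes $0$ to $g_H$ if $|\varphi-c|>\rho$, and contributes $\log|s|$ if $\varphi\equiv c$. So $(g_G-g_{G'})/\log|s|$ takes integer values on $K\setminus A$. It is constant by 2.2.1 (i). It vanishes outside the union of the discs $\Omega_\alpha$, by (L). Thus $g_G=g_{G'}$.

By 2.2.1 (ii) and the projection formula, the number
$$\operatorname{irr}(p_+H\otimes\mathcal E^{-c-s})-\operatorname{irr}(p_+H\otimes\mathcal E^{-c})\tag{3.4.2}$$
is the same for $H=G$ and for $H=G'$.

*Step 4: conclusion.* Since $z_\alpha$ is affine and nonconstant in $x$, the direct image of $\mathcal E^{z_\alpha}$ along the whole of $C\times\mathbb A^1\to C$ vanishes. By the localization triangle, the exponential factors of $p_+G'$ are among the $z_\alpha(a)$ with $a\in A$. By (L), they satisfy $|z_\alpha(a)-c|>\rho$. So (3.4.2) vanishes for $G'$.

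For $|s|$ close enough to $1$, the number (3.4.2) for $G$ equals $m_c(p_+G)\log|s|$. Hence $m_c(p_+G)=0$.

The complex $p_+G$ lies in degrees $-1$ and $0$. Its cohomology module $N$ in degree $-1$ consists of the sections of $G$ killed by $\partial_x$. After refining $C$, the connection $p^+N$ embeds in $G$. So $\operatorname{Exp}N\subset\operatorname{Exp}_xG$ for every $x\in K\setminus A$. Taking $x$ outside the discs $\Omega_\alpha$, we see that $c\notin\operatorname{Exp}N$. Since $m_c(p_+G)=0$, the class of $c$ does not occur in degree $0$ either. This proves 3.3.1 and theorem 2. ∎

## 4. Duality

**4.1.** We view $\mathcal D$-modules on $\mathbb A^n$ as modules over the Weyl algebra. The Fourier transform lets $\xi_i$ act as $\partial_i$ and $\partial_{\xi_i}$ act as $-x_i$. Up to a shift, it is the functor $\mathrm{pr}_{2+}(\mathrm{pr}_1^+(\cdot)\otimes\mathcal E^{-x\cdot\xi})$ [KL, 7.1].

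For a quadratic form $q$, let $\Phi_q\mathcal M$ be the Fourier transform of $\mathcal M\otimes\mathcal E^q$. This is the twist of $\mathcal M$ by an automorphism of the Weyl algebra. So $\Phi_q$ is an exact equivalence, and
$$\mathbb D\,\Phi_q\simeq(-\mathrm{id})^+\,\Phi_{-q}\,\mathbb D .\tag{4.1.1}$$
By 1.3.1 and theorem 2, there is a constant $\kappa$ depending only on $n$ such that for all $q$ and $\mathcal M$,
$$\delta(\Phi_q^{\pm1}\mathcal M)\le\delta(\mathcal M)^\kappa.\tag{4.1.2}$$
The following form of Noether normalization is probably well known.

**Lemma 4.1.3.** *If $\mathcal M$ is a holonomic module and $q$ is general, then $\Phi_q\mathcal M$ is a connection on $\mathbb A^n$.*

*Proof.* Let $Z\subset\mathbb C^{2n}$ be the support of the graded module of $\mathcal M$, for a filtration which is good with respect to the Bernstein filtration. It is a cone of dimension $\le n$. Let $Q$ be the Hessian matrix of $q$.

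For a nonzero point $(x,\xi)$, the equation $\xi+Qx=0$ imposes $n$ independent conditions on $Q$ if $x\ne0$, and has no solution if $x=0$. Since $\dim\mathbb P(Z)\le n-1$, the subspace $\xi+Qx=0$ meets $Z$ at most at $0$ for general $Q$. Then $\mathcal M$ is finitely generated over the ring generated by the commuting operators $\partial_i+(Qx)_i$. These are the coordinates acting on $\Phi_q\mathcal M$. ∎

**4.2.** We deduce the

**Proposition 4.2.1.** *There is a constant $\kappa$ depending only on $n$ such that for every $\mathcal M\in D^b_{\rm hol}(\mathbb A^n)$ and every subquotient $\mathcal N$ of some $\mathcal H^k\mathcal M$, the objects $\mathcal N$, $\mathbb D\mathcal N$ and $\mathbb D\mathcal M$ have irregular degree $\le\delta(\mathcal M)^\kappa$.*

*Proof.* By 4.1.3, we can choose $q$ such that $\Phi_q\mathcal M$ is smooth. Let $(\mathcal S,\mathcal P)$ be a bound for it. The module $\Phi_q\mathcal N$ is a subquotient of the connection $\mathcal H^k\Phi_q\mathcal M$. So it is a connection, and $(\emptyset,\mathcal P)$ is a bound for it. Replacing $u$ by $-u$ gives a bound for its dual.

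We conclude for $\mathcal N$ and $\mathbb D\mathcal N$ by (4.1.1) and (4.1.2). The cohomology modules of $\mathbb D\mathcal M$ are the duals of those of $\mathcal M$, so the last case follows from 1.3.1 (a). ∎

### 4.3. Proof of theorem 1 (ii)

Suppose first that the varieties are affine. Inverse images and tensor products were treated in 1.3.1. The direct image by a closed immersion $\iota:X\to\mathbb A^n$ is exact and commutes with duality, and $\iota^+\iota_+$ is a shift. So 1.3.1 and 4.2.1 settle duality and subquotients.

For $f:X\to Y\subset\mathbb A^m$, we embed $X$ in $\mathbb A^{m+n}$ by the graph of $f$. We then apply theorem 2 $n$ times and restrict to $Y$. If $X=\mathbb A^n$, $Y=\mathbb A^m$ and $\deg f,\delta(\mathcal M)\le d$, this gives
$$\delta(f_+\mathcal M)\le(4d)^{4^n}.\tag{4.3.1}$$

For nearby cycles, which form an exact functor, we may now suppose that $\mathcal M$ is a module. By Beilinson's construction [Bei], each generalized eigenspace of the monodromy on $\psi_g\mathcal M$ is a quotient of $\mathcal M\otimes g^+J$. Here $J$ is a regular meromorphic connection on $\mathbb A^1$ with its only pole at $0$. Since $\delta(J)=2$, the previous cases apply.

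In general, let $(X_i)$ be the chosen affine cover of $X$, and let $j_I:X_I\to X$ be the inclusions of the finite intersections. By the Čech resolution, $\mathcal M$ lies in the triangulated category generated by the $j_{I+}j_I^+\mathcal M$. So on an affine open set $Y'\subset Y$, the complex $f_+\mathcal M$ is built from direct images by the morphisms of affine varieties $X_I\cap f^{-1}(Y')\to Y'$. Similarly, the restriction of $f^+\mathcal N$ to $X_i$ is built from direct images from the affine open sets $X_i\cap f^{-1}(Y_J)$.

This settles direct and inverse images. Taking $f=\mathrm{id}$ shows that $\delta$ depends on the cover and on the embeddings at most polynomially. The other operations are local. ∎

## 5. Finiteness and comparison with slopes

**5.1.** We start with an observation. Let $Z\subset\mathbb A^n\times\mathbb A^1$ be a Boolean combination of the zero loci of a finite set $\mathcal P$ of polynomials, and suppose that $Z$ has finite fibres over $\mathbb A^n$. If $(x,z)\in Z(K)$, then $z$ is a root of a nonzero $P(x,\cdot)$ with $P\in\mathcal P$. Otherwise, the same elements of $\mathcal P$ would vanish at $(x,z)$ and at $(x,z')$ for almost all $z'$, and the fibre $Z_x$ would be infinite.

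### 5.2. Proof of theorem 1 (i)

By 1.3.1 (a), only finiteness remains to be proved. We may suppose that $X\subset\mathbb A^n$. By noetherian induction, $X$ is a finite disjoint union of smooth affine strata on each of which the inverse image of $\mathcal M$ is smooth. Polynomials defining the strata give a set $\mathcal S$ satisfying (S).

Every arc lies in a stratum $U$. Let $E$ be a cohomology module of the restriction of $\mathcal M$ to $U$. We apply 2.1.1 to a projective compactification of $U$ given by (G1). Let $Z\subset U\times\mathbb A^1$ be the union of the images of the graphs of the $\varphi_{ij}$. It is constructible, with finite fibres over $U$. For $x\in U(K)$, every element of $\operatorname{Exp}_xE$ is the class of a point of $Z_x$. Applying 5.1 to the finitely many pairs $(U,E)$, we get a set $\mathcal P$ satisfying (E). ∎

### 5.3. Proof of theorem 3 (i)

We work on an affine chart. Let $r$ be the rank of $E$. For each $F\in\langle E\rangle$, there is an integer $m$ with the following property. On every arc, the exponential factors of $F$ have the form $\sum_{j=1}^rn_j\varphi_j$, where the $\varphi_j$ are those of $E$ and the $n_j$ are integers between $-m$ and $m$.

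If $\varphi$ is a root of $P(x,u)$, then $n\varphi$ is a root of $P(x,u/n)$ when $n\neq 0$, and of $u$ when $n=0$. Taking resultants $r-1$ times as in 1.3.1 (d), we get a bound for $F$. The number of its polynomials depends on $m$, but their degrees are bounded in terms of $r$ and $\delta(E)$ alone. ∎

### 5.4. Proof of theorem 3 (ii)

We may suppose that $U$ is connected. Take a connection with $\delta(E)\le d$, and an affine chart of $U$. A polynomial of degree $\le d$ which is nonzero on this chart has a polar divisor of degree $O(d)$ on the projective variety. So its order along each component of $D$ is $O(d)$ in absolute value. Condition (E) on a general transverse arc and the Newton polygon show that the generic slopes are $O(d)$.

Conversely, consider the connections with rank $\le r$ and generic slopes $\le N$, where $N$ is an integer. Their Deligne–Malgrange lattices $L$ satisfy $\nabla L\subset L\otimes\Omega^1(\log D)(ND)$. By [Moc2, Theorem 1.1], all connections of rank $\le r$ with such a lattice occur as fibres of a single relative integrable connection on $S\times U$, with $S$ of finite type. By noetherian induction, it is enough to bound $\delta$ on a dense open subset of an irreducible $S$. We may replace $U$ by an affine chart in $\mathbb A^n$.

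The algebraic closure of $\mathbb C(S)$ is isomorphic to $\mathbb C$. So (G1) and 2.1.1 apply to the geometric generic fibre. The compactification, the $Y_i$, the bases, the $\varphi_{ij}$ and the $\Theta_i$ spread out over a variety $S'$ dominating $S$. After shrinking $S'$, they satisfy the first assertion of 2.1.1 on every fibre, and hence compute its exponential factors.

The sets $Z$ of 5.2 are then the fibres of one constructible subset of $S'\times\mathbb A^n\times\mathbb A^1$. So they are defined by polynomials of bounded degree, and we conclude with 5.1. ∎

## 6. Slopes and irregular periods

### 6.1. Proof of theorem 4

Let $\mathcal N$ be a complex on $\mathbb A^1$ with $\delta(\mathcal N)\le d$. Its slopes are the numbers $\log^+|\varphi|$ on the arcs $a+t$ and $1/t$. By (E), the nonzero ones are slopes of Newton polygons of polynomials of degree $\le d$ in two variables. So their numerators and denominators are $\le d$. With theorem 1, this proves the assertion on $f_+\mathcal M$. For $X=\mathbb A^n$, the bound is explicit by (4.3.1).

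Recall from [Tey] that $r$ is a nearby slope of $\mathcal M$ associated to $f$ if $\psi_f(\mathcal M\otimes f^+N)\ne0$ for some germ $N$ of meromorphic connection of slope $r$. This depends only on the formal type of $N$, so we may take $N$ algebraic. By theorem 1 and a graph embedding, we may suppose that $\mathcal M$ is a module on $\mathbb A^n\times\mathbb A^1$ and that $f$ is the last coordinate $t$.

We apply $\Phi_q$ in the first $n$ variables. It preserves the Kashiwara–Malgrange filtration along $t=0$, so
$$\psi_t(\Phi_q\mathcal M\otimes t^+N)\simeq\Phi_q\,\psi_t(\mathcal M\otimes t^+N).$$
For general $q$, the right-hand side is a nonzero connection by 4.1.3. So it is supported on the whole hyperplane $t=0$.

At a general point of this hyperplane, $\Phi_q\mathcal M\otimes t^+N$ has good formal structure. Its factors with $\varphi\ne0$ have no nearby cycles [Tey, §2], so it has a nonzero regular factor. Hence $r$ is a slope at $0$ of the restriction of $\Phi_q\mathcal M$ to a general line $\{\xi\}\times\mathbb A^1$. As in (4.1.2), the irregular degree of this restriction is bounded by a fixed power of $\delta(\mathcal M)$, and the first paragraph applies.

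The last assertion of theorem 4 follows from theorem 3 (i). ∎

### 6.2. Proof of theorem 5

Replacing $\mathcal M$ by $\mathcal M\oplus\mathcal M'[1]$, we must show that if all the $m_\varphi$ vanish on all arcs for $\mathcal M$, then the same holds for $f_+\mathcal M$. As in 4.3, we reduce to the projection $p$ of theorem 2.

In (3.1.2), the sections contribute $0$. Put $G_k=\mathcal H^kj^+\mathcal M_C$. For every $c\in K$, we have $\sum(-1)^kh_{G_k\otimes\mathcal E^{-c}}=0$. By 2.2.1 (ii), the multiplicities $m_\varphi$ of the direct image satisfy
$$\sum_\varphi m_\varphi\log^+|\varphi-c|=0 .$$
Comparing this relation for $c$ and for $c+s$, with $|s|>1$ close to $1$, gives $m_c=0$. ∎

### 6.3. Slopes alone are not functorial

Let $U=\{(y,x)\in\mathbb A^2:y\ne1\}$. Let $E_k$ be the direct image of $\mathcal E^{(w-1)^kx^2+2x}$ by the étale cover $w^k=1-y$ of $U$. On any arc, we have $|w-1|^k\le\max(1,|y|)$. So the slopes of $E_k$ on any curve are at most three times its intersection multiplicity with the line at infinity. This bound is independent of $k$.

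Put $a=(w-1)^k$. Since $ax^2+2x=a(x+1/a)^2-1/a$, the direct image of $E_k$ by the coordinate $y$ has the exponential factors $-1/(w-1)^k$. The branch through $w=1$ gives the slope $k$ at $y=0$. Thus a bound for the slopes on curves is not preserved by direct image when the rank is unbounded.

For nearby slopes, let $\mathcal M_k$ be the direct image of $\mathcal O$ by the inclusion of the curve $x=y^k$ in $\mathbb A^2$. It is regular, so it has no nonzero nearby slope [Tey, Theorem 4]. But its tensor product with the fixed module $\mathcal E^{1/x}$ has the nearby slope $k$ associated to $y$.
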